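\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\de}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\osf}{\omega_{\rm sf}}
\newcommand{\ogh}{\omega_{\rm GH}}
\newcommand{\ti}{\tilde}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Ricci bounds on elliptic surfaces]{Global Ricci curvature bounds for the K\"ahler-Ricci flow on elliptic surfaces}
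\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the normalized K\"ahler-Ricci flow on a minimal K\"ahler surface of Kodaira dimension one has uniformly bounded Ricci curvature on the whole surface, singular fibers included. The initial metric and the Kodaira types of the fibers are arbitrary. This proves the two-dimensional case of a conjecture of Hein, Lee and Tosatti. We also determine the growth of the full curvature tensor, which is of order $te^t$ exactly when the fibration is not isotrivial.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
Let $(X,\omega_0)$ be a compact K\"ahler manifold with semiample canonical bundle. The normalized K\"ahler-Ricci flow
\begin{equation}\label{krf}
\de_t\omega(t)=-\Ric(\omega(t))-\omega(t),\qquad \omega(0)=\omega_0,
\end{equation}
then exists for all $t\geq 0$. When $0<\kappa(X)<\dim X$, the flow shrinks the Calabi-Yau fibers of the Iitaka fibration $f:X\to B$. Song-Tian \cite{ST1,ST2} identified its weak limit as a twisted K\"ahler-Einstein metric on $B$, and in \cite{ST3} they bounded the scalar curvature on $X\times[0,\infty)$. Hein-Lee-Tosatti \cite{HLT} proved that the convergence is smooth, and the Ricci curvature bounded, on every compact set that avoids the singular fibers. They expected the Ricci bound to hold without this restriction.

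\begin{conj}[{\cite[Remark 1.4]{HLT}}]\label{conj}
If $K_X$ is semiample and $0<\kappa(X)<\dim X$, then the Ricci curvature of $\omega(t)$ is bounded on $X\times[0,\infty)$.
\end{conj}

Following an idea of Lott, they suggested that some elliptic surfaces might be handled by a parabolic form of the Gross-Wilson construction \cite{GW}.

Three later results come closest to this problem. Kong \cite{Ko} estimated derivatives of the Ricci curvature, again away from the singular fibers, and recorded Conjecture \ref{conj} as open. Lee-Tosatti-Zhang \cite{LTZ} proved Gromov-Hausdorff convergence of the flow. L. Zhang and Z. Zhang \cite{ZZ} proved that the scalar curvature converges uniformly on $X$. None of these gives a pointwise Ricci bound at a singular fiber. For surfaces, Tosatti-Zhang \cite{TZ} showed that the full curvature stays bounded if and only if no fiber contains a rational curve. To our knowledge the Ricci bound was not known on any elliptic surface that has such a fiber. For surfaces of general type, bi-Lipschitz models of the flow were given by Lott \cite{Lo}.

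\subsection{Setup}\label{setup}
From now on $X$ is a compact K\"ahler surface with $K_X$ nef and $\kappa(X)=1$. Then $K_X$ is semiample, and $f:X\to B$ is a relatively minimal elliptic fibration over a compact Riemann surface. These are all the surfaces to which Conjecture \ref{conj} applies. We do not assume that $X$ is projective or that $f$ has a section, and we allow multiple fibers. The fibration is \emph{isotrivial} if its $j$-function is constant. This holds if and only if there is no fiber of type ${}_mI_b$ or $I_b^*$ with $b\geq1$.

\subsection{Main results}
\begin{thm}\label{main}
Conjecture \ref{conj} holds in complex dimension two. That is, for $X$ as above and any K\"ahler metric $\omega_0$, there is $C>0$ such that
\[
\sup_X|\Ric(\omega(t))|_{\omega(t)}\leq C\qquad\text{for all }t\geq0.
\]
\end{thm}

The proof also determines the size of the full curvature tensor. We write $a\asymp b$ when $C^{-1}b\leq a\leq Cb$ for a uniform constant $C$.

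\begin{thm}\label{rate}
In the same setting, the following hold for $t\geq 0$.
\begin{enumerate}
\item If $f$ is not isotrivial, then $\sup_X|\Rm(\omega(t))|_{\omega(t)}\asymp(1+t)e^t$.
\item If $f$ is isotrivial and some fiber contains a rational curve, then $\sup_X|\Rm(\omega(t))|_{\omega(t)}\asymp e^t$.
\end{enumerate}
\end{thm}
In the only remaining case the curvature is bounded, by \cite{TZ}.

\subsection{Overview of the proof}
We pass to the unnormalized flow, with time $s=e^t$, for which the fibers have fixed area. Near any fiber the Ricci form is $-\ddbar v$, where $v$ solves a heat equation. This local potential is also used in \cite{ZZ}. Our task is to bound $\ddbar(sv)$.

We first show that the flow is uniformly equivalent to a semi-flat metric at all points whose distance from the singular fiber exceeds a fixed multiple of the fiber diameter. This is a scale-invariant version of the trace estimate of Tosatti \cite{To} and Fong-Zhang \cite{FZ}. We then work on the universal covers of the fibers, as in \cite{GTZ}.

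The remaining region is treated one time slice at a time. We compare the flow with a model metric through a Dirichlet problem. The boundary values are essentially functions on the base, so they can be removed by subtracting a harmonic function. If the monodromy is finite, a compactness argument supplies the model.

At an $I_b$ fiber the model is the Ooguri-Vafa metric \cite{OV}, with poles placed according to the areas of the components. This metric was used for K3 surfaces in \cite{GW,CVZ}. It contains Taub-NUT regions of size $\ell\asymp(\log s)^{-1/2}$, and these are the main difficulty. On Taub-NUT space the moment map is a harmonic function of linear growth that is not pluriharmonic, so the Liouville theorem that a blowup argument would need is false. Instead we write down a model $\ti V$ for $sv$ with bounded complex Hessian, and prove that the error has Dirichlet energy $O(\ell^6)$. This is just enough for a pointwise bound.

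At an $I_b^*$ fiber we add two poles of negative charge. This idea goes back to Sen \cite{Se}, and underlies the hyperk\"ahler gluing constructions in \cite{Fo,SS,Sa}, where those poles are replaced by Atiyah-Hitchin spaces. We have to keep the complex structure of $X$ fixed. We do so with an explicit birational change of coordinates, and we fill in the cores with metrics that need not be Ricci-flat.

\begin{rmk}
Conjecture \ref{conj} remains open in dimension three and higher. Our argument uses Kodaira's classification and the fact that the base is a curve. It does not use the asymptotic expansion of \cite{HLT}.
\end{rmk}

\subsection{Organization of the paper}
Section \ref{s2} collects known estimates and describes a neighborhood of a fiber. Section \ref{s3} treats the semi-flat region. The models for $I_b$ and $I_b^*$ fibers are built in Section \ref{s4}, and Section \ref{s5} contains the estimates near the singular fibers. Theorems \ref{main} and \ref{rate} are proved in Section \ref{s6}.

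\section{Known estimates and local structure}\label{s2}
\subsection{Conventions and known estimates}
Put $\omega_s=s\,\omega(\log s)$ for $s\geq1$, so that $\de_s\omega_s=-\Ric(\omega_s)$. Multiplying $\omega_0$ by a constant rescales this flow parabolically, so we may assume that the smooth fibers have area $2\pi$. Unless stated otherwise, norms and traces are those of $\omega_s$. We write $\Delta=\tr\ddbar$, $R=\tr\Ric$ and $\Box=\de_s-\Delta$. Theorem \ref{main} says that the function
\[
Q(s)=\max\Big\{1,\ \sup_{1\leq s'\leq s}\ \sup_X\ s'|\Ric(\omega_{s'})|\Big\}
\]
is bounded. No constant below depends on $Q$.

A \emph{chart} is a locally biholomorphic map from a Euclidean ball in $\C^2$. A family of K\"ahler metrics has \emph{bounded geometry at scale $r$} if each point is the center of a chart of radius $cr$ in which the metric is uniformly equivalent to the Euclidean one and has $k$-th derivatives $O(r^{-k})$, for every $k$. A function is \emph{$O(a)$ at scale $r$} if its $k$-th derivatives in such charts are $O(ar^{-k})$ for every $k\geq0$.

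We use three known results about the flow.
\begin{enumerate}
\item[(K1)] \cite[Theorem 1.1 and \S\S2--3]{ST3} There are a K\"ahler form $\omega_B$ on $B$ and a smooth volume form $\mu$ on $X$, with $\ddbar\log\mu=f^*\omega_B$, such that $u=\log(\omega_s^2/s\mu)$ satisfies
\[
|u|+s|\nabla u|^2+s|R|+s\tr f^*\omega_B\leq C.
\]
\item[(K2)] (Parabolic Schwarz lemma, see \cite[\S4]{ST1}.) If $\hat\omega$ is a fixed K\"ahler metric with $|\Rm(\hat\omega)|_{\hat\omega}\leq r^{-2}$, then $H=\tr\hat\omega$ satisfies $\Box\log H\leq Cr^{-2}H$. If $z$ is holomorphic, then $\Box\log|\nabla z|^2\leq0$ wherever $dz\neq0$.
\item[(K3)] \cite{ShW} If $\omega_s$ is uniformly equivalent to the Euclidean metric in a chart of radius $r$ for $s\in[s_0-r^2,s_0]$, then its $k$-th derivatives are $O(r^{-k})$ on the concentric ball of radius $r/2$ for $s\in[s_0-r^2/2,s_0]$.
\end{enumerate}

\begin{lma}\label{gradR}
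For $s\geq2$ we have $|\nabla R|\leq CQ(s)s^{-3/2}$ on $X$.
\end{lma}
\begin{proof}
If $\Box h=0$, then $\Box|\nabla h|^2\leq0$ and $\Box h^2=-2|\nabla h|^2$. The maximum principle gives the standard estimate $|\nabla h|(s)\leq(s-s')^{-1/2}\sup|h(s')|$ for $s'<s$. Since $\Box R=|\Ric|^2$, Duhamel's formula on $[s-\sigma,s]$, with $\sigma\leq s/2$, gives
\[
|\nabla R|\leq C\sigma^{-1/2}s^{-1}+C\sigma^{1/2}Q^2s^{-2}.
\]
Take $\sigma=s/(2Q^2)$.
\end{proof}

\subsection{A neighborhood of a fiber}\label{nbhd}
We refer to \cite[Chapters III and V]{BHPV} for the theory of elliptic fibrations. Fix a point of $B$ and a small disc around it. If the fiber over this point has multiplicity $m>1$, we pull back by $z\mapsto z^m$ and normalize. This gives an unramified cover, to which we lift the flow.

In all cases we obtain a relatively minimal fibration $f:U\to D=\{|z|<3r_0\}$ without multiple fibers, whose fibers $X_z$ are smooth for $z\neq0$. We shrink $r_0$ whenever convenient. Let $U^*=U\setminus X_0$, and let $C_k$ be the components of $X_0$. We distinguish two cases.
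\begin{itemize}
\item In the \emph{finite case}, $j$ has no pole at $0$. This includes smooth fibers. We put $L=1$, and define $\beta\in(0,1]$ by letting $12(1-\beta)$ be the vanishing order of the discriminant.
\item In the \emph{logarithmic case}, $X_0$ has type $I_b$ or $I_b^*$ with $b\geq1$. We put $L=|\log|z||$, and $\beta=1$ or $\beta=\frac12$ respectively.
\end{itemize}
Fix a nowhere vanishing holomorphic $2$-form $\Omega$ on $U$, and write $\omega_A=f_*(\Omega\wedge\bar\Omega)=A\,i\,dz\wedge d\bar z$. Then $A\asymp|z|^{2\beta-2}L$, and the flat metric of area $2\pi$ on $X_z$ has diameter $\asymp\sqrt L$. Put
\begin{equation}\label{scales}
\rho=\sqrt s\,|z|^\beta,\qquad d=(s|z|^2A)^{1/2}\asymp\rho\sqrt L .
\end{equation}
For small $r_0$ we have $d^2\leq s/2$.

\subsection{The Ricci potential}
Define $v$ on $U$ by $\omega_s^2=s\,e^v\,\Omega\wedge\bar\Omega$, and put $V=sv$. Then
\begin{equation}\label{veq}
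\de_s\omega_s=\ddbar v=-\Ric,\qquad \Box v=-1/s,\qquad \Delta V=-sR.
\end{equation}

\begin{lma}\label{vbound}
On $\{|z|\leq2r_0\}$ we have $|v|+s|\nabla z|^2+s|\nabla v|^2\leq C$.
\end{lma}
\begin{proof}
The function $v-u$ is smooth, independent of $s$, and harmonic on each fiber. So it is a smooth function of $z$, and $v$ is bounded by (K1). By (K2) and \eqref{veq}, $\Box\log(s|\nabla z|^2e^v)\leq0$. By (K1), $s|\nabla z|^2$ is bounded on $\{|z|=2r_0\}$, so it is bounded inside by the maximum principle. The bound for $\nabla v$ now follows from (K1).
\end{proof}

\begin{lma}\label{local}
Let $\B$ be a chart of radius $r$ in $\{|z|\leq 2r_0\}$, with $r^2\leq s_0/2$. Suppose that $\omega_s$ is uniformly equivalent to the Euclidean metric on $\B\times[s_0-r^2,s_0]$, and that $V(\cdot,s_0)=V_1+V_2$ on $\B$. Then at the center of $\B$, at time $s_0$,
\[
s_0|\Ric|\leq C\Big(1+\sup_\B|\ddbar V_1|+r^{-2}\fint_\B|V_2|\Big).
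\]
\end{lma}
\begin{proof}
By the Poincar\'e lemma and H\"ormander's estimate, there is a pluriharmonic function $h$ on $\B$ with $\fint_\B|V_1-h|\leq Cr^2\sup|\ddbar V_1|$. The function $G=s_0(v+\log(s/s_0))-h$ satisfies $\Box G=0$ and $|\de_sG|=s_0|R|\leq C$. Hence the average of $|G|$ over $\B\times[s_0-r^2,s_0]$ is at most $r^2$ times the right hand side. By (K3), interior estimates for $\Box G=0$ apply, and they bound $\ddbar G=-s_0\Ric$.
\end{proof}

\subsection{The semi-flat form}
The next two lemmas are variants of the $\de\bar\de$-lemmas in \cite{GW,He}.

\begin{lma}\label{section}
There are a holomorphic section $\Sigma$ of $U\to D$ and real numbers $c_k$ such that, for all $s$, the current $\omega_s-2\pi[\Sigma]-\sum c_k[C_k]$ is $\ddbar$-exact on $U$.
\end{lma}
\begin{proof}
By \eqref{veq} it suffices to take $s=1$. Let $\Sigma_0$ be any section. The surface $U$ retracts onto $X_0$, and the kernel of the intersection form on $\bigoplus\R C_k$ is spanned by the fiber. So there are $c_k'$ such that $\omega_1$ is cohomologous to $2\pi[\Sigma_0]+\sum c'_k[C_k]$.

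Represent the latter current, modulo $\ddbar$, by a smooth form $\alpha$. The exact $(1,1)$-form $(\omega_1-\alpha)/2\pi$ is the Chern form of a Hermitian holomorphic line bundle $\mathcal L$. The bundle $\mathcal L(\Sigma_0)$ has degree one on the smooth fibers, so $f_*\mathcal L(\Sigma_0)$ is free of rank one. The divisor of a generator is a section $\Sigma$ plus a combination of the $C_k$. The Poincar\'e-Lelong formula gives the claim.
\end{proof}

\begin{lma}\label{ddbar}
Let $D'\subset D$ be a disc centered at $0$, and let $\gamma$ be a smooth closed real $(1,1)$-form on $f^{-1}(D')$ with $\int_{C_k}\gamma=0$ for all $k$. If $\gamma$ is $\ddbar$-exact over some annulus centered at $0$, then it is $\ddbar$-exact on $f^{-1}(D')$.
\end{lma}
\begin{proof}
Write $\gamma=d\alpha$ with $\alpha$ real. The class of $\alpha^{0,1}$ in $H^1(f^{-1}(D'),\mathcal O)$ is a section of the line bundle $R^1f_*\mathcal O$ over $D'$. Over the annulus, the hypothesis says that this section is the $(0,1)$-part of a monodromy invariant class in $H^1(X_z,\R)$.

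By the local invariant cycle theorem, that class is the restriction of a closed real $1$-form on $f^{-1}(D')$. After we subtract this form from $\alpha$, the section vanishes over the annulus, hence everywhere. So $\alpha^{0,1}$ is $\bar\de$-exact, and $\gamma$ is $\ddbar$-exact.
\end{proof}

Locally over $D\setminus\{0\}$, write $X_z=\C_\xi/(\Z+\tau(z)\Z)$ with $\Sigma=\{\xi=0\}$. The semi-flat form is
\[
\osf=2\pi\,\ddbar\frac{(\im\xi)^2}{\im\tau}.
\]
It is globally defined on $U^*$, it satisfies $\osf\geq0$ and $\osf^2=0$, and it is flat of area $2\pi$ on each fiber. The translations by $\theta_1+\theta_2\tau(z)$, with $\theta\in\R^2/\Z^2$, are holomorphic and preserve $\osf$. For a tensor $S$, we denote by $S^\perp$ the difference between $S$ and its average under these translations.

Let $\vartheta$ be the odd theta function and $\eta_{\rm D}$ the Dedekind function. The N\'eron function
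\[
\mathcal N=\log|\vartheta(\xi,\tau)/\eta_{\rm D}(\tau)|^2-2\pi(\im\xi)^2/\im\tau
\]
is well defined on $U^*$ and satisfies $\ddbar\mathcal N=2\pi[\Sigma]-\osf$. By Lemma \ref{section} we can therefore write $\omega_s=\osf+\ddbar\Psi$ on $U^*$, with $\Psi$ smooth and $\de_s\Psi=v$. Define
\[
\underline\Psi=\frac1{4\pi}f_*\big(\Psi\,(\omega_s+\osf)\big),\qquad\psi=\Psi-\underline\Psi,\qquad\eta=\ddbar\underline\Psi .
\]
Then $\eta=f_*(\omega_s^2)/4\pi$, and integration by parts on the fibers gives $\de_s\underline\Psi=f_*(v\,\omega_s)/2\pi$. Thus
\begin{equation}\label{decomp}
\omega_s=\osf+\eta+\ddbar\psi,\qquad\eta\asymp s\,\omega_A,\qquad|\de_s\psi|\leq C,
\end{equation}
and $\psi$ vanishes somewhere on each fiber. We omit $f^*$ from the notation for pullbacks from the base.

\section{The semi-flat region}\label{s3}
\subsection{Coordinates}\label{coords}
Let $\hat\omega_s=\osf+s\,\omega_A$. Then $\hat\omega_s^2=4\pi s\,\Omega\wedge\bar\Omega\asymp\omega_s^2$. Fix $(z_0,s_0)$ with $|z_0|\leq r_0$ and $\rho\geq1$, and evaluate $\rho$, $d$ and $L$ at this point. Over $\{|z-z_0|<\frac34|z_0|\}$, choose $\tau$ so that $\tau(z_0)$ lies in the standard fundamental domain. Then $\im\tau(z_0)\asymp L$. In the coordinates
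\[
z=z_0+|z_0|z_1,\qquad\xi=d\sqrt{\im\tau(z_0)}\;\xi_1,
\]
we have
\[
d^{-2}\hat\omega_{s_0}=2\pi\,\ddbar\frac{(\im\xi_1)^2}{\im\tau(z)/\im\tau(z_0)}+\frac{A(z)}{A(z_0)}\,i\,dz_1\wedge d\bar z_1 .
\]
The function $\im\tau$ is positive and harmonic, and $A/\im\tau$ is the squared modulus of a holomorphic function. So both ratios in this formula are $\asymp1$, with bounded derivatives, for $|z_1|\leq\frac12$. The periods have size $O(1/\rho)$ in the coordinate $\xi_1$. Hence $\hat\omega_{s_0}$ has bounded geometry at scale $d$ over $\{|z_1|\leq\frac12\}$.

\subsection{Equivalence with the semi-flat metric}
\begin{prop}\label{outer}
There is $K>0$ such that $\omega_s\asymp\hat\omega_s$ on $\{|z|\leq r_0,\ \rho\geq K\}$.
\end{prop}
\begin{proof}
Since the volume forms are comparable, it suffices to bound $\tr\hat\omega_s$. Put $p=\tr(s\,\omega_A)\leq\tr\hat\omega_s$. From $2s\,\omega_A\wedge\omega_s=p\,\omega_s^2$ we get $\omega_s|_{X_z}\asymp p\,\osf|_{X_z}$.

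\emph{Step 1.} Let $P\geq1$, and suppose that $p\leq P$ on
\[
\mathcal Q=\{|z-z_0|\leq|z_0|/2\}\times[s_0-d^2,s_0].
\]
We claim that $\tr\hat\omega_{s_0}\leq C_0$ over $z_0$ at time $s_0$, provided $\rho\geq K_0(P)$. Here $C_0$ does not depend on $P$.

Let $H=\tr\hat\omega_{s_0}$. By (K2) and \eqref{decomp},
\[
\Box\log H\leq Cd^{-2}H,\qquad\Box\psi=\de_s\psi-2+\tr(\osf+\eta)\geq cH-C.
\]
On each fiber the flat Laplacian of $\psi$ is $O(P)$. The Green's function of the flat torus therefore gives
\begin{equation}\label{psibound}
|\psi|\leq CPL\leq CPd^2\rho^{-2}.
\end{equation}
Let $\chi=1-4|z-z_0|^2/|z_0|^2-(s_0-s)/d^2$. Since $|\nabla z|^2\leq CP|z_0|^2d^{-2}$, we have $\Box\log\chi\leq CPd^{-2}\chi^{-2}$ where $\chi>0$.

For a large constant $a$, consider $G=\log(\chi^2H)-aPd^{-2}\psi$ on $\mathcal Q\cap\{\chi>0\}$. At a maximum point,
\[
0\leq d^2\,\Box G\leq CH+CP\chi^{-2}-aP(cH-C).
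\]
So $\chi^2H\leq C$ at that point, with $C$ independent of $P$. If $\rho\geq K_0(P)$, then $aPd^{-2}|\psi|\leq1$ by \eqref{psibound}. The claim follows.

\emph{Step 2.} Let $K'\geq K_0(P)$ be large, and let $\mathcal O=\{|z|\leq2r_0,\ \rho\geq K'\}$, a subset of space-time. Suppose that $p\leq P$ on $\mathcal O\cap\{s\leq s_2\}$. We claim that $p\leq C_1$ on the same set, where $C_1$ is independent of $P$, $K'$ and $s_2$.

Where $|z|\geq3^{-1/\beta}r_0$, this is Lemma \ref{vbound}. Where $|z|\leq r_0$ and $\rho\geq3K'$, we have $\mathcal Q\subset\mathcal O$ and Step 1 applies. At each remaining point we have $K'\leq\rho\leq3K'$ and $s>s_1$, where $s_1$ is defined by $\sqrt{s_1}\,r_0^\beta=3K'$.

For $s\geq s_1$, let $r(s)$ be the value of $|z|$ at which $\rho=3K'$, and put
\[
b(s)=s\,r(s)^{2\beta-2}L(r(s)).
\]
Then $s\,b'/b\leq C_2$, with $C_2$ independent of $K'$. By (K2) and \eqref{veq},
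\[
\Box\log\big(b\,|\nabla z|^2e^{C_2v}\big)\leq0\qquad\text{on }\{\rho\leq3K',\ s_1\leq s\leq s_2\}.
\]
The function $b|\nabla z|^2$ is bounded at $s=s_1$ by Lemma \ref{vbound}, and on $\{\rho=3K'\}$ by Step 1. So it is bounded throughout. Since $sA\asymp b$ when $K'\leq\rho\leq3K'$, the claim follows.

Now take $P=2C_1$. By continuity in $s_2$, we get $p\leq C_1$ on all of $\mathcal O$. Step 1 then proves the proposition with $K=3K'$.
\end{proof}

\subsection{Consequences}
\begin{prop}\label{outer2}
After increasing $K$, the following hold on $\{|z|\leq r_0/2,\ \rho\geq K\}$.
\begin{enumerate}
\item[(i)] $\omega_s$ has bounded geometry at scale $d$, and $|\psi|\leq CL$.
\item[(ii)] For every $k$, we have $\psi^\perp=O(d^2\rho^{-k})$ and $v^\perp=O(\rho^{-k})$ at scale $d$.
\item[(iii)] $\osc_{X_z}V\leq CL\sup_{X_z}s|\Ric|$.
\item[(iv)] $s|\Ric|\leq C(1+Q\rho^{-2})$.
\end{enumerate}
\end{prop}
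\begin{proof}
Item (i) follows from Proposition \ref{outer}, (K3) and \eqref{psibound}.

For (ii), use the coordinates of \S\ref{coords}, and take norms over the set $\{|z_1|\leq\frac14,\ |\xi_1|\leq1\}$. The translations have the form $\xi_1\mapsto\xi_1+h(z_1)$, with $h$ holomorphic and $O(1/\rho)$. A tensor $S$ on $U^*$ is periodic in these coordinates, so
\[
\|S^\perp\|_{C^j}\leq C_j\rho^{-1}\|S^\perp\|_{C^{j+1}}.
\]
We iterate this for $S=d^{-2}\omega_s$ and $S=v$, which are bounded in every $C^j$ by (i). This gives the estimate for $v^\perp$, and the corresponding one for $\omega_s^\perp=\ddbar\psi^\perp$. The Poisson equation on the fibers then bounds $|\psi^\perp|$, and Schauder estimates bound its derivatives.

Item (iii) follows from the Poisson equation on $X_z$, because $\ddbar V=-s\Ric$ and $\omega_s|_{X_z}\asymp\osf|_{X_z}$.

For (iv), put $V_1=f_*(V\omega_s)/2\pi$. Then $\ddbar V_1=f_*(-sR\,\omega_s^2)/4\pi$, which is bounded by $Cs\,\omega_A$. By (iii), $|V-V_1|\leq CQL$. Now apply Lemma \ref{local} with $r\asymp d$, and use \eqref{scales}.
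\end{proof}

\section{The model metrics}\label{s4}
\subsection{Statement}
In this section we are in the logarithmic case. Put $(z',n)=(z,b)$ for an $I_b$ fiber, and $(z',n)=(\sqrt z,2b)$ for an $I_b^*$ fiber. Consider the toric surface with charts
\begin{equation}\label{toric}
\big(w\,z'^{\,k+1},\ w^{-1}z'^{\,-k}\big),\qquad k\in\Z .
\end{equation}
Let $Y_k$ be the component of $\{z'=0\}$ on which $wz'^k$ is a coordinate. Let $Y$ be the quotient of the part where $|z'|$ is small by $w\mapsto z'^nw$.

For a suitable coordinate $z$, Tate uniformization gives $U=Y$ in the case $I_b$. In the case $I_b^*$, it identifies $U$ with the minimal resolution of $Y/\iota$, where $\iota(z',w)=(-z',1/w)$. In both cases $\Sigma=\{w=1\}$, and we take $\Omega=dz'\wedge dw/w$. For large $\lambda$, put
\[
\zeta=\lambda z',\qquad\Lambda=n\log\lambda,\qquad\ell=\Lambda^{-1/2},\qquad U_\lambda=\{|\zeta|<\lambda^{1/2}\}.
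\]
Given a metric with bounded geometry at scale $\ell$ in injective charts, fix a cover by balls $\B_j$ of radius $\ell$ with bounded overlap. Define
\[
\|F\|_*=\sum_j\sup_{\B_j}|F| .
\]

\begin{prop}\label{model}
For all large $\lambda$ there are a K\"ahler metric $\ti\omega$ and a smooth function $\ti V$ on $U_\lambda$ with the following properties. Norms are those of $\ti\omega$, and constants do not depend on $\lambda$.
\begin{enumerate}
\item[(a)] $\ti\omega$ has bounded geometry at scale $\ell$ in injective charts, and $|\ddbar\ti V|\leq C$.
\item[(b)] $\ti\omega^2=\frac12\lambda^2e^{F_1}\Omega\wedge\bar\Omega$ and $\Delta_{\ti\omega}\ti V=1+F_2$, where $\|F_1\|_*+\|F_2\|_*\leq C$.
\item[(c)] For $|\zeta|\geq1$ we have $\ti\omega=\osf+\frac{\lambda^2}{8\pi}\omega_A+\ddbar e_1$, and $\ti V-e_2$ is a function of $z$. Here $e_1$ and $e_2$ are $O(e^{-|\zeta|})$ at scale $\ell$.
\item[(d)] $\int_{C_k}\ti\omega=\int_{C_k}\omega_s$ for every component $C_k$ of $X_0$.
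\item[(e)] Every Lipschitz function $g$ with compact support in $U_\lambda$ satisfies
\begin{equation}\label{sob}
\|g\|_{L^4(\B_j)}\leq C\|\nabla g\|_{L^2}\qquad\text{for all }j.
\end{equation}
\item[(f)] With suitable base points, $\ell^{-2}\ti\omega$ converges smoothly to the Taub-NUT metric as $\lambda\to\infty$.
\end{enumerate}
\end{prop}

\subsection{The Gibbons-Hawking ansatz}\label{gh}
We use the Legendre transform description of the ansatz \cite{HKLR}. Let $\nu:\R\to\Z$ be a step function, independent of $\lambda$, with jumps $q_j$ at points $x_j$, such that
\begin{equation}\label{nu}
\nu(x+1)=\nu(x)+n,\qquad\int_0^1(\nu(x)-nx)\,dx=0 .
\end{equation}
On $\R_x\times\C_\zeta$, let $r_j$ be the Euclidean distance to $(x_j,0)$. Let $W_0$ be the harmonic function with poles $q_j/2r_j$ that is $1$-periodic in $x$, whose mean in $x$ is $-n\log|\zeta|$, and whose other Fourier modes decay as $\zeta\to\infty$. Write
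\[
W_0=-n\log|\zeta|+\de_x^2\Phi_1,
\]
where $\Phi_1$ is periodic with mean zero. Then $\Phi_1$ is harmonic off the axis $\{\zeta=0\}$. All its derivatives are $O(e^{-|\zeta|})$ for $|\zeta|\geq1$. Put $T=n\log(\lambda/|\zeta|)$ and $W=\Lambda+W_0$, and define
\[
\Phi=\tfrac12Tx^2-\tfrac14|\zeta|^2(T+n)+\Phi_1,\qquad
\ti V=\tfrac12|\zeta|^2(T+n)-|\zeta|\,\de_{|\zeta|}\Phi_1 .
\]
Off the axis, direct computation gives
\[
\de_x^2\Phi=W,\qquad\Delta_{\R^3}\Phi=0,\qquad\Delta_{\R^3}\ti V=2W.
\]

On $\{|x|\leq1,\ |\zeta|\leq2\}$, we integrate the expansion of $W$ twice in $x$. The constants of integration are radial functions of $\zeta$ with smooth Laplacian. Hence
\begin{align}
\Phi&=\Lambda\Big(\frac{x^2}2-\frac{|\zeta|^2}4\Big)+\sum_{|x_j|\leq2}\frac{q_j}2\Big((x-x_j)\arsinh\frac{x-x_j}{|\zeta|}-r_j\Big)\notag\\
&\qquad+(c_1x+c_0)\log|\zeta|+\Phi_2,\label{Phi}\\
\ti V&=\frac\Lambda2|\zeta|^2+\sum_{|x_j|\leq2}\frac{q_j}2r_j+V_0,\label{Vt}
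\end{align}
where $\Phi_2$ and $V_0$ are smooth and independent of $\lambda$. For $x\neq x_j$ it follows that
\begin{equation}\label{axis}
\de_x\Phi=-\nu(x)\log|\zeta|+\text{(smooth)}.
\end{equation}
Indeed, the coefficient of $-\log|\zeta|$ is a step function with the same jumps as $\nu$. It also satisfies \eqref{nu}, because $\de_x\Phi_1$ has mean zero.

Where $W>0$, we solve $\log|w|=\de_x\Phi$ for $x$, and put $\K=x\log|w|-\Phi$. Differentiating gives
\begin{equation}\label{GH}
\ogh:=2\ddbar\K=\frac i2W\,d\zeta\wedge d\bar\zeta+\frac i2W^{-1}\theta\wedge\bar\theta,\qquad\theta=\frac{dw}w-2\Phi_{x\zeta}\,d\zeta,
\end{equation}
and $\operatorname{Re}\theta=W\,dx$. This is the Gibbons-Hawking metric with potential $W$, and $x$ is the moment map for the rotation of $w$. We have
\[
\ogh^2=\tfrac12\lambda^2\,\Omega\wedge\bar\Omega,\qquad\Delta_{\ogh}\ti V=(2W)^{-1}\Delta_{\R^3}\ti V=1.
\]
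The shift $x\mapsto x+1$ corresponds to $w\mapsto z'^{-n}w$, and it preserves $\ogh$ and $\ti V$. Moreover
\[
\K=\frac{(\log|w|)^2}{2T}+\frac14|\zeta|^2(T+n)-\Phi_1-\frac{(\de_x\Phi_1)^2}{2T}.
\]
Applying $2\ddbar$ to the first two terms gives $\osf+\frac{\lambda^2}{8\pi}\omega_A$. So (c) holds for $\ogh$ and $\ti V$.

By \eqref{axis}, the metric extends smoothly over a segment of the axis on which $\nu=k$ and $W>0$. This segment corresponds to the curve $Y_k$. At a point $x_j$ where $\nu$ jumps from $k$ to $k+1$, formula \eqref{Phi} gives
\[
|w\zeta^{k+1}|^2=(r_j+x-x_j)e^{h},\qquad|w^{-1}\zeta^{-k}|^2=(r_j-x+x_j)e^{-h},
\]
with $h$ smooth in $(x,\zeta)$. So $x$ and $r_j$ are smooth in the chart \eqref{toric}, and $\ogh$ extends there as a K\"ahler metric, as in \cite{Le} and \cite[\S3]{GW}. If both ends of the segment are such unit jumps, the area of $Y_k$ is $2\pi$ times its length.

Finally, put $(\hat x,\hat\zeta)=\Lambda(x,\zeta)$ and $\hat r_j=\Lambda r_j$. In these variables $\Lambda\ogh$ is the Gibbons-Hawking metric with potential $W/\Lambda$. Up to an error that is $O(1/\Lambda)$ in $C^\infty$, this potential equals $1+\sum_{|x_j|\leq2}q_j/2\hat r_j$ on $\{|x|\leq1,\ |\zeta|\leq2\}$. For $1\leq|\zeta|\leq\lambda^{1/2}$ it equals $T/\Lambda\in[\frac12,1]$, up to the same error.

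In our applications each $q_j$ is $1$, $-2$ or $-4$. So $\ogh$ has bounded geometry at scale $\ell$ on the set where $\hat r_j\geq10$ for all negative poles, and it converges to Taub-NUT at each unit pole after rescaling. On the same set $|\ddbar\ti V|\leq C$. For $|\zeta|\geq1$ this is clear from the definition of $\ti V$. For $|\zeta|\leq2$ it follows from \eqref{Vt}, because all derivatives of $\Lambda V_0$ of order at least one in $(\hat x,\hat\zeta)$ are bounded.

\subsection{Fibers of type $I_b$}
Let $\nu$ be increasing, and equal to $k$ on an interval of length $\frac1{2\pi}\int_{Y_k}\omega_s$. Translate it so that \eqref{nu} holds. All jumps equal $1$, so $\ti\omega=\ogh$ is defined on all of $U_\lambda$. Properties (a)--(d) and (f) hold, with $F_1=F_2=0$.

\subsection{Fibers of type $I_b^*$}
The fiber contains the images $C_0,\dots,C_b$ of $Y_0,\dots,Y_b$, each with multiplicity two. It also contains two exceptional curves $E_\pm$ over the fixed points $w=\pm1$ of $Y_0$, and two exceptional curves $E'_\pm$ that meet $C_b$. Counted with multiplicity, the areas add up to $2\pi$. So there are numbers
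\[
0=a_0\leq a_1<a_2<\dots<a_{b+4}\leq a_{b+5}=\tfrac12
\]
for which the areas of $C_k$, $E_\pm$ and $E_\pm'$, divided by $2\pi$, are respectively
\[
a_{k+3}-a_{k+2},\qquad a_2\pm a_1,\qquad(\tfrac12-a_{b+3})\pm(\tfrac12-a_{b+4}),
\]
up to the order within each pair. Let $\nu$ be the odd function satisfying \eqref{nu} with $\nu=k-2$ on $(a_k,a_{k+1})$. Its only negative jumps, modulo $1$, are at $0$ and $\frac12$. The function $\Phi$ is even in $x$, so the ansatz is $\iota$-invariant.

Fix $\delta>0$ smaller than a quarter of each gap $a_{k+1}-a_k$ with $2\leq k\leq b+2$. For $|\zeta|\leq1$ we have $W\geq\frac34\Lambda$ on the set where $\hat r_j\geq10$ for all negative poles. Hence $\ogh$ and $\ti V$ are defined on the part of $U_\lambda$ where $|\hat\zeta|\geq10$ or $a_2+\delta\leq x\leq a_{b+3}-\delta$. The complement has two components.

We extend the model over the component that contains $E_\pm$. The other one is treated in the same way, with $\frac12-x$ and $(i^bwz'^b)^{-1}$ in place of $x$ and $w$. The substitution $w\mapsto-w$ exchanges $E_+$ and $E_-$, so in this local construction we may assume that $E_+$ has area $2\pi(a_2+a_1)$.

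The jump of $\nu$ at $0$ is $-2m$, where $m=2$ if $a_1>0$ and $m=1$ if $a_1=0$. We subtract from $\Phi$ a constant and a multiple of $\log|\zeta|$, which does not change $\ogh$. Then, with $\hat r=|(\hat x,\hat\zeta)|$, formula \eqref{Phi} gives near the origin
\begin{equation}\label{core}
\begin{split}
\log|w|&=\hat x-m\arsinh(\hat x/|\hat\zeta|)+O(|\hat x|/\Lambda),\\
\Lambda\K&=\tfrac12\hat x^2+\tfrac14|\hat\zeta|^2-m\hat r+O(\hat r^2/\Lambda).
\end{split}
\end{equation}

\emph{A second toric chart.} Let $M$ be the minimal resolution of $(\C_{\hat\zeta}\times\C^*_w)/\iota$. It does not depend on $\lambda$, and it contains the region that we have to fill in. Consider the $\iota$-invariant functions
\[
\hat\zeta^\sharp=\hat\zeta\,\frac{w+1}{w-1},\qquad w^\sharp=\frac{(w+1)^2}{w},\qquad p_1=\frac{w^\sharp}{\hat\zeta^\sharp},\qquad p_2=\frac{w^\sharp}{(\hat\zeta^\sharp)^2}.
\]
They satisfy
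\begin{equation}\label{sharp}
d\hat\zeta^\sharp\wedge\frac{dw^\sharp}{w^\sharp}=d\hat\zeta\wedge\frac{dw}w,\qquad
\hat\zeta^2=(\hat\zeta^\sharp)^2-\frac4{p_2}=\frac{w^\sharp(w^\sharp-4)}{p_1^2}.
\end{equation}
The pairs $(w^\sharp,1/p_1)$ and $(p_1,1/p_2)$ identify two open subsets of $M$ with $\C^2$, and these subsets cover $M\setminus\Sigma$. They are the toric charts \eqref{toric} with $k=-1$ and $k=-2$, in the variables $(\hat\zeta^\sharp,w^\sharp)$. The toric curves with indices $-1$ and $0$ are $E_-$ and $C_0$. The set $M_m\subset M$ where $p_m$ is finite is a smooth affine surface:
\begin{align*}
M_1&=M\setminus C_0=\{(w^\sharp-2)^2-\hat\zeta^2p_1^2=4\},\\
M_2&=M\setminus(C_0\cup E_-)=\{p_1^2-\hat\zeta^2p_2^2=4p_2\}.
\end{align*}
We may therefore evaluate the ansatz of \S\ref{gh} at $(\hat\zeta^\sharp,w^\sharp)$ in place of $(\hat\zeta,w)$. This gives functions $x^\sharp$, $\K^\sharp$, $\ti V^\sharp$ and a K\"ahler metric $\ogh^\sharp$ on the subset
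\begin{equation}\label{dom}
\{|\hat\zeta^\sharp|\leq30,\ 10/\Lambda\leq x^\sharp\leq a_2+3\delta\}
\end{equation}
of $M$. By \eqref{sharp}, $\ogh^\sharp$ has the same volume form as $\ogh$.

\emph{Patching.} Let $\mathcal T$ be the part of the tube $\{|\hat\zeta|\leq20\}$ that contains $E_\pm$ and is bounded by $\{x=a_2+2\delta\}$. Define $\mathcal T_0\subset\mathcal T$ in the same way, with $10$ and $\delta$ in place of $20$ and $2\delta$. For a large constant $K_2$, let
\[
\mathcal C=\{|\hat\zeta|\leq20,\ |p_m|\leq K_2\}.
\]
This is a compact subset of $M_m$. By \eqref{core}, $|p_m|\asymp e^{\hat x}(\hat r+\hat x)^{-m}$ near the origin of the $\sharp$ chart, and $|p_m|$ increases with $x^\sharp$. Together with \eqref{sharp}, this shows that $\mathcal T\setminus\mathcal C$ lies in \eqref{dom}.

Both versions of the ansatz are thus defined on $\mathcal T\setminus(\mathcal T_0\cup\mathcal C)$. There we choose the lift with $x>0$. If $K_2$ is large then $\hat x$ is large on this overlap, and $\log|w|\geq\frac34\hat x$. Hence
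\[
\hat\zeta^\sharp/\hat\zeta=1+O(e^{-3\hat x/4}),\qquad w^\sharp/w=1+O(e^{-3\hat x/4}),
\]
and the same estimates hold for derivatives, since these ratios are holomorphic.

By \eqref{Phi} and \eqref{GH}, the metric $\Lambda\ogh$ is uniformly Euclidean on the overlap in the coordinates $(\hat\zeta,\log w)$. In these coordinates, all derivatives of $\Lambda\K$ and $\Lambda\ti V$ of order at least one are $O(\hat x)$. The only exception is a term $c\Lambda\log|\hat\zeta|$ in $\Lambda\K$ on the part where $x\geq a_2+\delta$. This term contributes the smooth function $c\Lambda\log|\hat\zeta^\sharp/\hat\zeta|$ to the difference of the potentials, and $\Lambda=O(\hat x)$ on that part. Therefore
\begin{equation}\label{overlap}
\K^\sharp-\K,\ \ \ti V^\sharp-\ti V=O(\ell^2e^{-\hat x/2})\qquad\text{at scale }\ell .
\end{equation}

Let $\chi$ be a cutoff that is $O(1)$ at scale $\ell$, equals $1$ on $\mathcal T_0$, and vanishes outside $\mathcal T$. Outside $\mathcal C$ we put
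\[
\K'=\chi\K^\sharp+(1-\chi)\K,\qquad\ti V'=\chi\ti V^\sharp+(1-\chi)\ti V.
\]
For large $K_2$, estimate \eqref{overlap} shows that $2\ddbar\K'$ extends over the axis as a K\"ahler metric with bounded geometry at scale $\ell$. The errors $F_1$ and $F_2$ are supported on the overlap, where they are $O(e^{-\hat x/2})$. The tube has cross-section of size $\ell$, so these errors contribute a convergent geometric series to $\|\cdot\|_*$.

\emph{The core.} By \eqref{core}, as $\lambda\to\infty$ the functions $\Lambda\K'$ converge locally smoothly on $M_m\setminus\mathcal C$ to a strictly plurisubharmonic function $\K_\infty$. This function tends to $+\infty$ at infinity in $M_m$. Choose $c$ larger than the values of $\K_\infty$ near $\mathcal C$. Since $M_m$ is affine, it carries a strictly plurisubharmonic function $\varphi$ with $c+1<\varphi<c+2$ on the compact set $\mathcal C'=\mathcal C\cup\{\K_\infty\leq c+3\}$.

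On $\{c\leq\K_\infty\leq c+3\}$ we replace $\Lambda\K'$ by a regularized maximum of $\Lambda\K'$ and $\varphi$. On the rest of $\mathcal C'$ we replace it by $\varphi$. This defines $\ti\omega$ on all of $\mathcal T$, and $\Lambda\ti\omega$ converges smoothly to a K\"ahler metric on $\mathcal C'$. By \eqref{Vt}, $\Lambda(\ti V'-V_0(0))$ is bounded in $C^\infty$ on compact subsets of $M_m\setminus\mathcal C$. We cut this function off to zero inside $\mathcal C'$, and call the resulting potential $\ti V$ again. The new errors are $O(1)$ on a bounded number of balls $\B_j$. This proves (a), (b) and (c). Property (f) holds at the pole $a_2$.

\emph{Areas.} By \eqref{axis} and our normalization of $\Phi$, the potential has the singularity $-\big(\sum_{0<a_j<x}a_j\big)\log|\zeta|$ along the axis, in either chart. So near $E_+\cup E_-\cup C_0$, the form $\ti\omega/2\pi$ is cohomologous to the divisor
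\[
a_1E_-+(a_1+a_2)C_0+(a_1+a_2+a_3)C_1 .
\]
All components are $(-2)$-curves. The intersection numbers of this divisor with $E_+$, $E_-$ and $C_0$ are therefore $a_2+a_1$, $a_2-a_1$ and $a_3-a_2$, as required. The curves $C_1,\dots,C_{b-1}$ have the correct areas by \S\ref{gh}. This proves (d).

\subsection{The Sobolev inequality}
It remains to prove (e), for both types of fiber. By (a) and the local Sobolev-Poincar\'e inequality, it suffices to show that
\begin{equation}\label{avg}
\Big|\fint_{\B_j}g\Big|^2\leq C\Lambda\,\|\nabla g\|_{L^2}^2 .
\end{equation}
Fix $K_3$ so that $\ti\omega=\ogh$ on $\{|\hat\zeta|\geq K_3\}$. Every point lies within distance $C\ell$ of this set. By the local Poincar\'e inequality, we may replace $\B_j$ in \eqref{avg} by the preimage of a Euclidean ball of radius $1/\Lambda$ in $\{|\hat\zeta|\geq K_3\}\subset(\R/\Z)\times\C$.

Let $G(x,\zeta)$ be the average of $g$ under the rotation of $w$, computed on $Y$. By \eqref{GH}, the Euclidean Dirichlet energy of $G$ over $\{|\hat\zeta|\geq K_3\}$ is at most $C\|\nabla g\|^2_{L^2}$. Extend $G$ to $\{|\hat\zeta|\leq K_3\}$ by inversion in the circle $|\hat\zeta|=K_3$. This at most doubles the energy.

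Now compare the averages of $G$ over concentric dyadic regions. At radius $r\in[1/\Lambda,1]$ we use balls, and consecutive averages differ by at most $Cr^{-1/2}\|\nabla G\|_{L^2}$. At radius $r\geq1$ we use products of $\R/\Z$ with annuli. Consecutive averages then differ by at most a constant times the $L^2$ norm of $\nabla G$ over the two annuli. After $O(\log\lambda)$ such steps $G$ vanishes. By Cauchy-Schwarz, the square of the first average is at most $C(\Lambda+\log\lambda)\|\nabla G\|_{L^2}^2$. This proves \eqref{avg} and completes the proof of Proposition \ref{model}.\qed

\section{Estimates near the singular fibers}\label{s5}
\subsection{A comparison lemma}
In this section, integrals, $L^p$ norms and $\|\cdot\|_*$ are taken over a set $N$, the preimage of a closed disc, with respect to a reference metric $\ti\omega$.

\begin{lma}\label{compare}
Let $\ti\omega$ be a K\"ahler metric near $N\subset\{|z|\leq r_0\}$, with bounded geometry at scale $\ell\leq1$ in injective charts. Suppose that \eqref{sob} holds for functions that vanish on $\de N$. Let $s_0\geq 2$, and assume that $\omega_{s_0}=\ti\omega+\ddbar\phi$ and $\omega_{s_0}^2=(1+F)\ti\omega^2$ on $N$.
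\begin{enumerate}
\item[(i)] We have $\sup_N|\phi|\leq\sup_{\de N}|\phi|+C\ell^2\|F\|_*$. If $\phi=0$ on $\de N$, then also $\|\nabla\phi\|_{L^2}\leq C\ell^3\|F\|_*$.
\item[(ii)] Suppose that $|\phi|\leq C\ell^2$, that $1+F\asymp1$, and that $\ti\omega\leq C\omega_s$ on $\de N\times[s_0-\ell^2,s_0]$. Then $\omega_s\asymp\ti\omega$ on $N\times[s_0-\ell^2/2,s_0]$.
\end{enumerate}
\end{lma}
\begin{proof}
(i) Let $\sigma=|F|\ti\omega^2$, so that $\sigma(N)\leq C\ell^4\|F\|_*$. If $g$ vanishes on $\de N$, then summing \eqref{sob} over the balls gives
\begin{equation}\label{dual}
\int|g|^4d\sigma\leq C\|F\|_*\|\nabla g\|_{L^2}^4,\qquad\int|g|\,d\sigma\leq C\ell^3\|F\|_*\|\nabla g\|_{L^2}.
\end{equation}
Let $k\geq k_0:=\sup_{\de N}|\phi|$ and $g=(\phi-k)_+$. Since $F\ti\omega^2=\ddbar\phi\wedge(\omega_{s_0}+\ti\omega)$ and $\omega_{s_0}>0$, integration by parts gives
\begin{equation}\label{energy}
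\|\nabla g\|_{L^2}^2\leq C\int i\de g\wedge\bar\de g\wedge(\omega_{s_0}+\ti\omega)\leq C\int g\,d\sigma .
\end{equation}
Put $m(k)=\sigma(\{\phi>k\})$. By H\"older's inequality and \eqref{dual}, for $k'>k$ we get
\[
(k'-k)^4m(k')\leq\int g^4d\sigma\leq C\|F\|_*^2\,m(k)^3 .
\]
Stampacchia's iteration lemma gives $m(k)=0$ for
\[
k=k_0+C\|F\|_*^{1/2}\sigma(N)^{1/2}\leq k_0+C\ell^2\|F\|_*.
\]
For this $k$, \eqref{energy} forces $g=0$. The same argument applies to $-\phi$. If $\phi$ vanishes on $\de N$, the energy bound follows from \eqref{energy} with $k=0$ and from \eqref{dual}.

(ii) Put $\phi_s=\phi-\int_s^{s_0}v\,ds'$. Then $\omega_s=\ti\omega+\ddbar\phi_s$ and $|\phi_s|\leq C\ell^2$ for $s\in[s_0-\ell^2,s_0]$. Let $H=\tr\ti\omega$ and $\chi=1-(s_0-s)/\ell^2$. We have $\Box\phi_s=v-2+H$. So (K2) gives, for a large constant $a$,
\[
\ell^2\,\Box\big(\log(\chi H)-a\ell^{-2}\phi_s\big)\leq\chi^{-1}+C-H .
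\]
The maximum principle yields $\chi H\leq C$. Since $\omega_s^2\asymp\ti\omega^2$, the metrics are equivalent where $\chi\geq\frac12$.
\end{proof}

\subsection{The finite case}
\begin{prop}\label{finite}
In the finite case, for every large $M$ and all $s\geq s(M)$, we have
\[
|\Rm|\leq C,\qquad s|\Ric|\leq C_M+CM^{-2}Q(s)\qquad\text{on }\{|z|\leq r_0/2\},
\]
where $C$ does not depend on $M$.
\end{prop}
\begin{proof}
\emph{Step 1: a reference metric.} Let $y^2=x^3+g_2(z)x+g_3(z)$ be the minimal Weierstrass model of $U$ with zero section $\Sigma$. Let $k=12(1-\beta)$ be the order of its discriminant. Since $j$ is finite, $g_2$ and $g_3$ vanish to order at least $k/3$ and $k/2$. Hence
\[
y^2=x^3+\alpha^{-4k}g_2(\alpha^{12}Z)\,x+\alpha^{-6k}g_3(\alpha^{12}Z)
\]
is a holomorphic family over a disc in $Z$ of any fixed radius, for all small $\alpha\in\C$ including $0$. The discriminant is $Z^k$ times a unit and $j$ is finite, so the Kodaira type does not depend on $\alpha$.

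The only possible singularity is a rational double point of constant type, and a deformation of constant type is locally trivial. The minimal resolutions $U^\alpha$ therefore form a smooth family, with total space $\mathcal U$. For $\alpha=s^{-1/(24\beta)}$, the substitution $z=\alpha^{12}Z$ identifies $U^\alpha$ with a neighborhood of $X_0$ in $U$. Under this identification $\rho=|Z|^\beta$, and $\sqrt s\,\Omega$ is a bounded unit times the nowhere vanishing form $dZ\wedge dx/y$.

The $\R$-divisor $2\pi\Sigma+\sum c_kC_k$ of Lemma \ref{section} extends to $\mathcal U$. It has positive degree on every component of every fiber over the $(Z,\alpha)$-space, so it is relatively ample. Choose a smooth representative modulo $\ddbar$ that is positive along these fibers, and add a large multiple of $\ddbar|Z|^2$. We obtain K\"ahler forms $\Theta_\alpha$ on $U^\alpha\cap\{\rho\leq2M\}$ that depend smoothly on $\alpha$, including at $\alpha=0$. They satisfy
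\[
\Theta_\alpha^2\asymp\omega_s^2,\qquad\omega_s=\Theta_\alpha+\ddbar\phi .
\]
Using the N\'eron function, we can also write $\Theta_\alpha=\osf+\ddbar\theta_\alpha$ on $\{Z\neq0\}$, with $\theta_\alpha$ jointly smooth. In this step constants may depend on $M$.

Let $N=\{\rho\leq M\}$. By \eqref{decomp}, $\phi+\theta_\alpha-\psi$ is constant on the smooth fibers. Subtract from $\phi$ the harmonic function of $z$ that has the same values as $\phi+\theta_\alpha-\psi$ on $\de N$. By Proposition \ref{outer2}(i), we then have $|\phi|\leq C_M$ on $\de N$. The hypotheses of Lemma \ref{compare} hold with $\ell=1$, by compactness of the family and Proposition \ref{outer}. Hence $\omega_{s'}\asymp\Theta_\alpha$ on $N$ for $s'\in[s-\frac12,s]$.

Apply this once with $M=4K$, and combine it with (K3) and Proposition \ref{outer2}(i). We find that the flow has bounded geometry at scale $1$ on $\{|z|\leq r_0/2\}$, with constants independent of $M$. In particular $|\Rm|\leq C$.

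\emph{Step 2: the Ricci curvature.} On $\{\rho\geq M/2\}$ the desired estimate is Proposition \ref{outer2}(iv). Let $h$ be the harmonic function of $z$ that agrees with $V|_\Sigma$ on $\{\rho=M\}$. By Proposition \ref{outer2}(iii) and (iv),
\[
|V-h|\leq C(1+QM^{-2})\qquad\text{on }\de N.
\]
Also $|\Delta(V-h)|=s|R|\leq C$. By Step 1, $\Delta$ is a uniformly elliptic operator in divergence form on a compact family of domains. The weak maximum principle gives
\[
|V-h|\leq C(1+QM^{-2})+C_M\qquad\text{on }N .
\]
Lemma \ref{local}, with $r\asymp1$ and $V_1=h$, now gives the estimate on $\{\rho\leq M/2\}$.
\end{proof}

\subsection{The logarithmic case}
\begin{prop}\label{log}
In the logarithmic case, for all large $s$ we have
\[
|\Rm|\leq C\log s,\qquad s|\Ric|\leq C+Cs^{-1/12}Q(s)\qquad\text{on }\{|z|\leq r_0/2\}.
\]
Moreover, $\omega_s$ is uniformly equivalent on $\{\rho\leq s^{1/24}\}$ to a model metric $\ti\omega$ with $\lambda\asymp\sqrt s$.
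\end{prop}
\begin{proof}
Fix a large $s$, and let $N=\{\rho\leq s^{1/24}\}$. Proposition \ref{outer2} gives both estimates on $\{\rho\geq\frac14s^{1/24}\}$, so we work on $N$.

\emph{Step 1: the Dirichlet problem.} Let $\lambda\asymp\sqrt s$, and take $\ti\omega$ and $\ti V$ from Proposition \ref{model}. Then $N\Subset U_\lambda$. The volume of $N$ is $O(s^{1/12}\log s)$, so $N$ meets at most $s^{1/8}$ of the balls $\B_j$. Hence
\begin{equation}\label{count}
\|F\|_*\leq s^{1/8}\sup_N|F|\quad\text{for any function }F,\qquad\operatorname{diam}(N,\ti\omega)\leq Cs^{1/8}.
\end{equation}
By \eqref{decomp}, properties (c) and (d), and Lemma \ref{ddbar}, we can write $\omega_s=\ti\omega+\ddbar\phi$ on a neighborhood of $N$. The function $\phi-\psi^\perp+e_1$ is constant on the fibers near $\de N$.

Let $\chi$ be a cutoff function of $\rho/s^{1/24}$ that equals $1$ near $\de N$ and vanishes for $\rho\leq\frac12s^{1/24}$. By Proposition \ref{outer2}(ii) and property (c), the functions $\chi\psi^\perp$, $\chi V^\perp$, $\chi e_1$ and $\chi e_2$ are $O(s^{-2})$ at scale $\ell$. We replace $\ti\omega$ by $\ti\omega+\ddbar(\chi(\psi^\perp-e_1))$. By \eqref{count}, properties (a), (b), (e) and (f) still hold on $N$. Now $\phi$ is a function of $z$ near $\de N$. After subtracting a harmonic function of $z$, we have
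\[
\omega_s=\ti\omega+\ddbar\phi\ \text{ on }N,\qquad\phi=0\ \text{ on }\de N .
\]
Define $F$ by $1+F=\omega_s^2/\ti\omega^2=2s\lambda^{-2}e^{v-F_1}$.

\emph{Step 2: the oscillation of $v$.} First take $\lambda=C_0\sqrt s$, with $C_0$ so large that $\ti\omega^2\geq4\omega_s^2$. Then $\tr\ti\omega\geq4$, so $\Delta\phi\leq-2$. Lemma \ref{compare}(i) and \eqref{count} give $|\phi|\leq Cs^{1/8}$.

Since $|\Delta v|\leq C/s$, the function $v-C\phi/s$ is subharmonic and $v+C\phi/s$ is superharmonic. By Proposition \ref{outer}, $\de N$ has $\omega_s$-diameter at most $Cs^{1/8}$. Using $|\nabla v|\leq Cs^{-1/2}$, we obtain
\begin{equation}\label{oscv}
\osc_Nv\leq\osc_{\de N}v+Cs^{-7/8}\leq Cs^{-3/8}.
\end{equation}

\emph{Step 3: the metric.} Now repeat Step 1, with $\lambda$ chosen so that $\lambda^2=2se^v$ at some point of $N$. By (b), \eqref{count} and \eqref{oscv}, we have $\|F\|_*\leq C$. Lemma \ref{compare}(i) gives
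\begin{equation}\label{phi}
|\phi|\leq C\ell^2,\qquad\|\nabla\phi\|_{L^2}\leq C\ell^3 .
\end{equation}
The boundary hypothesis of Lemma \ref{compare}(ii) follows from (c) and Proposition \ref{outer}. So $\omega_{s'}\asymp\ti\omega$ on $N$ for $s'\in[s-\ell^2/2,s]$. By (K3), $\omega_s$ has bounded geometry at scale $\ell$ on $\{\rho\leq\frac12s^{1/24}\}$, and there $|\Rm|\leq C\ell^{-2}\leq C\log s$.

\emph{Step 4: the Ricci curvature.} Let $\varkappa$ be the value of $-sR$ at some point of $N$. Then $|\varkappa|\leq C$. By Lemma \ref{gradR} and \eqref{count},
\[
\sup_N|sR+\varkappa|\leq CQs^{-3/8},\qquad\|sR+\varkappa\|_*\leq CQs^{-1/4}.
\]
Put
\[
\phi'=V-\varkappa\ti V-\chi(V^\perp-\varkappa e_2)-h,
\]
where $h$ is the harmonic function of $z$ for which $\phi'=0$ on $\de N$. Such an $h$ exists because the other terms add up to a function of $z$ near $\de N$. We have
\[
2\ddbar V\wedge\omega_s=-sR\,\omega_s^2,\qquad2\ddbar\ti V\wedge\ti\omega=(1+F_2)\ti\omega^2 .
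\]
Since $\omega_s=\ti\omega+\ddbar\phi$, it follows that
\begin{equation}\label{key}
2\ddbar\phi'\wedge\omega_s=F_3\,\ti\omega^2-2\varkappa\,\ddbar\ti V\wedge\ddbar\phi,
\end{equation}
where
\[
F_3=-(sR+\varkappa)(1+F)+\varkappa(F-F_2)+O(s^{-1}),\qquad\|F_3\|_*\leq C(1+Qs^{-1/4}).
\]

Multiply \eqref{key} by $\phi'$ and integrate over $N$. We integrate by parts on the left and in the last term, using that $\omega_s$ and $\ddbar\ti V$ are closed. Since $\omega_s\asymp\ti\omega$ and $|\ddbar\ti V|\leq C$, the second inequality in \eqref{dual}, applied to $F_3$, gives
\[
\|\nabla\phi'\|_{L^2}^2\leq C\ell^3\|F_3\|_*\|\nabla\phi'\|_{L^2}+C\|\nabla\phi\|_{L^2}\|\nabla\phi'\|_{L^2}.
\]
By \eqref{phi}, we conclude that $\|\nabla\phi'\|_{L^2}\leq C\ell^3(1+Qs^{-1/4})$.

Finally, let $\B$ be an injective chart of radius $c\ell$ centered in $\{\rho\leq\frac14s^{1/24}\}$, and let $\phi'_\B$ be the average of $\phi'$ over $\B$. The cutoff $\chi$ vanishes on $\B$. By the Poincar\'e inequality,
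\[
\fint_\B|\phi'-\phi'_\B|\leq C\ell^{-1}\|\nabla\phi'\|_{L^2}\leq C\ell^2(1+Qs^{-1/4}).
\]
Apply Lemma \ref{local} with $V_1=\varkappa\ti V+h+\phi'_\B$ and $V_2=\phi'-\phi'_\B$. It gives $s|\Ric|\leq C(1+Qs^{-1/4})$ at the center of $\B$.
\end{proof}

\section{Proof of the main theorems}\label{s6}
\subsection{The Ricci curvature bound}
Cover $B$ by the images of finitely many discs $\{|z|<r_0/2\}$ as in \S\ref{nbhd}. On each disc we apply Proposition \ref{finite}, with $M$ large, or Proposition \ref{log}. We obtain constants $s_*$ and $C$ such that
\[
\sup_Xs|\Ric(\omega_s)|\leq C+\tfrac12Q(s)\qquad\text{for all }s\geq s_* .
\]
Since $Q$ is finite and nondecreasing, it follows that $Q(s)\leq\max\{Q(s_*),2C\}$ for all $s$. As $|\Ric(\omega(t))|_{\omega(t)}=s|\Ric(\omega_s)|_{\omega_s}$, Theorem \ref{main} is proved.\qed

\subsection{The growth of the curvature tensor}
We have $|\Rm(\omega(t))|_{\omega(t)}=e^t|\Rm(\omega_s)|_{\omega_s}$. The fibration is isotrivial exactly when the logarithmic case does not occur. So the upper bounds in Theorem \ref{rate} follow from Propositions \ref{finite} and \ref{log}.

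Suppose that a fiber contains a rational curve, which is automatic if $f$ is not isotrivial. We argue as in \cite{TZ}. The induced metric on the normalization of the curve may be branched. It has constant area, total curvature at least $4\pi$, and Gauss curvature at most $C\sup_X|\Rm(\omega_s)|$. Hence $\sup_X|\Rm(\omega_s)|\geq c>0$ for all $s\geq1$. This proves (2), and also the lower bound in (1) on bounded time intervals.

Now let $f$ be non-isotrivial, and suppose that $\sup_X|\Rm(\omega_s)|=o(\log s)$ along some sequence $s\to\infty$. Choose a fiber in the logarithmic case, with base points as in Proposition \ref{model}(f). By Step 3 in the proof of Proposition \ref{log}, a subsequence of $\ell^{-2}\omega_s$ converges smoothly to a metric on $\R^4$ that is uniformly equivalent to Taub-NUT. This limit is complete and simply connected. It is flat, because $\ell^{-2}\asymp\log s$. So it is Euclidean, which contradicts the cubic volume growth of Taub-NUT. This completes the proof of Theorem \ref{rate}.\qed

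\end{document}
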